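\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Xf}{X_{\mathrm{free}}}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Determinants of inhomogeneous random matrices]
{Fuglede--Kadison Determinants of Inhomogeneous Random Matrices}
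\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $n\times n$ random matrix with independent entries, arbitrary
mean and arbitrary variance profile, and let $\Xf$ be the matrix-valued
circular element with the same mean and profile. We prove that
\[
   \frac1n\log|\det X|=\log\Delta(\Xf)+o(1)
\]
when the variances of the entries tend to zero, however slowly, and
$\frac1n\E\|X\|_{\mathrm{HS}}^2$ and $\Delta(\Xf)^{-1}$ stay bounded. Here
$\Delta$ is the Fuglede--Kadison determinant. The entries need uniformly
integrable squares and a small-ball bound, such as a bounded density.
It follows that the eigenvalue distribution of $X$ is asymptotic to the
Brown measure of $\Xf$, with no structural hypothesis on the mean or the
profile. In particular, the circular law holds for every sequence of doubly
stochastic profiles whose largest entry tends to zero. Without the
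small-ball bound this last statement is false.

The proof uses no estimate of the least singular value. A stable polynomial
shows that $\E|\det X|^2\ge\Delta(\Xf)^{2n}$. A convex minimization selects a
diagonal regularization that gives a matching upper bound for a truncated
fourth moment. Concentration then carries these two bounds to the typical
value of the determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}
\label{sec:intro}

We study random matrices
\[
   X=A+\sum_{i,j=1}^n\sigma_{ij}\,\xi_{ij}\,E_{ij}.
\]
Here $A\in M_n(\C)$ and $\sigma_{ij}\ge0$ are deterministic, $E_{ij}$ are the
matrix units, and the $\xi_{ij}$ are independent real or complex random
variables with $\E\xi_{ij}=0$ and $\E|\xi_{ij}|^2=1$. The matrix $S=(s_{ij})$,
$s_{ij}=\sigma_{ij}^2$, is the \emph{variance profile}. Replacing the $\xi_{ij}$
by $*$-free standard circular variables $c_{ij}$ in a tracial von Neumann
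algebra $(\mathcal M,\tau)$ gives the \emph{free model}
\[
   \Xf=A\otimes1+\sum_{i,j=1}^n\sigma_{ij}\,E_{ij}\otimes c_{ij}.
\]
Its Fuglede--Kadison determinant is
$\Delta(\Xf)=\exp(\tr_n\otimes\tau)(\log|\Xf|)$, where $\tr_n=\frac1n\Tr$. Its
Brown measure \cite{Brown} is the probability measure $\nu$ on $\C$ with
$\log\Delta(\Xf-z)=\int\log|w-z|\,d\nu(w)$ for all $z$.

The free model is a matrix-valued semicircular element with non-Hermitian
coefficients, and its determinant can be computed. Mai and Speicher \cite{MS}
expressed it through Gurvits' capacity when $A=0$, and Kargin
\cite[Corollary~1.5]{Kargin} gave a finite-dimensional variational formula
for every $A$. Both papers ask whether such determinants are limits of
determinants of random block matrices, with a fixed number of blocks whose
size tends to infinity. For recent convergence theorems in that regime see
\cite{HanPoly,HanAdj,CKMYZ}. We ask instead whether the free model already
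computes the determinant of $X$ itself, uniformly in the dimension.

Two bodies of work bear on this question. The first is the theory of
intrinsic freeness \cite{BBvH,BvH}. It compares the singular values of $X$ and
$\Xf$ when the individual entries are small. It does not reach the
determinant, which can depend on exponentially small singular values.

The second concerns the eigenvalues of $X$. Tao and Vu \cite{TV} proved
universality for the constant profile $s_{ij}=1/n$ and an arbitrary mean.
Centered matrices with $s_{ij}=O(1/n)$ were treated in \cite{AEK,CHNR}, under
lower bounds or quantitative irreducibility assumptions on the profile. For
sparser profiles, the main test problem has been the circular law when $S$ is
doubly stochastic \cite{JJLO,Tik,HanGen}. Han \cite{HanBand} recently reached
the optimal bandwidth for band matrices. For doubly stochastic profiles
without such a geometry, the results known to us require
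$\max s_{ij}\le n^{-c}$ for a specific constant $c>0$. The obstacle is the
control of the smallest singular values of $X-z$.

We show that smallness of the entries is enough. It is measured by
\[
   \sigma_*^2:=\frac1n\sum_{i=1}^n\max_js_{ij}\ \le\ \max_{i,j}s_{ij}.
\]
Fix $L\ge1$, $\beta\in(0,1]$ and a function $\omega$ with $\omega(T)\to0$ as
$T\to\infty$. We assume that, for all $i,j$,
\begin{align}
   \E\bigl[|\xi_{ij}|^2;\,|\xi_{ij}|>T\bigr]&\le\omega(T)
      &&(T\ge1),\tag{H1}\label{H1}\\
   \PP\bigl(|\xi_{ij}-w|\le t\bigr)&\le Lt^{\beta}
      &&(w\in\C,\ t>0).\tag{H2}\label{H2}
\end{align}
Both conditions hold if the $\xi_{ij}$ have a common law with a bounded density
on $\mathbb R$ or on $\C$. Constants $C,c>0$ depend only on $L$ and $\beta$. We
write $\log^-t=\max(0,-\log t)$.

\begin{theorem}[Determinant comparison]
\label{thm:main}
Assume \eqref{H1} and \eqref{H2}. For every $K\ge1$ and $\eps>0$ there is
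$\sigma_0=\sigma_0(K,\eps,\omega,L,\beta)>0$ with the following property. For
every $n$, $A$ and $S$ such that
\[
   \tfrac1n\E\|X\|_{\mathrm{HS}}^2\le K,\qquad
   \sigma_*\le\sigma_0,\qquad \Delta(\Xf)>0,
\]
one has
\begin{equation}\label{eq:main}
   \boxed{\;
   \Bigl|\frac1n\E\log|\det X|-\log\Delta(\Xf)\Bigr|
   \le\eps\sqrt{1+\log^-\Delta(\Xf)}\; }
\end{equation}
and, for all $t>0$,
\begin{equation}\label{eq:tail}
   \PP\Bigl(\bigl|\log|\det X|-\E\log|\det X|\bigr|\ge tn\Bigr)
   \le2e^{-cn\min(t,t^2)}.
\end{equation}
If $\omega(T)\le LT^{-\beta}$, then \eqref{eq:main} holds for all
$0<\sigma_*\le\frac1{10}$ with
\[
   \eps=C_K\Bigl(\frac{\log\log(1/\sigma_*)}{\log(1/\sigma_*)}\Bigr)^{1/2},
\]
where $C_K$ depends only on $K,L,\beta$.
\end{theorem}

The case $\Delta(\Xf)=0$ is covered by Theorem~\ref{thm:second} below: then
$\det X=0$ almost surely. The factor $\log^-\Delta(\Xf)$ cannot be removed, and
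the error cannot in general be smaller than a multiple of
$1/\log(1/\sigma_*)$; see Section~\ref{sec:scalar}.

Since the mean is arbitrary, the theorem applies to $X-z$ and therefore
determines the empirical eigenvalue distribution $\mu_X$.

\begin{theorem}[Eigenvalues for an arbitrary mean and profile]
\label{thm:brown}
For each $n$ let $X_n$ be an $n\times n$ matrix as above, satisfying
\eqref{H1} and \eqref{H2} with the same $\omega,L,\beta$. Let $\nu_n$ be the
Brown measure of its free model. If
\[
   \sup_n\tfrac1n\E\|X_n\|_{\mathrm{HS}}^2<\infty
   \qquad\text{and}\qquad\sigma_*(X_n)\to0,
\]
then almost surely, for every bounded continuous $\varphi:\C\to\mathbb R$,
\[
   \int\varphi\,d\mu_{X_n}-\int\varphi\,d\nu_n\longrightarrow0 .
\]
\end{theorem}

The profile may be reducible, triangular or arbitrarily sparse. The mean may
be far from normal, and the noise may be exponentially small. In all these
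cases the logarithmic potential of $\nu_n$ is given by the variational
formula of \cite{Kargin}. For doubly stochastic profiles it is explicit.

\begin{corollary}[Circular law for doubly stochastic profiles]
\label{cor:circular}
Assume \eqref{H1} and \eqref{H2}. If $X_n$ is centered, its profile has all row
and column sums equal to $1$, and $\sigma_*(X_n)\to0$, then $\mu_{X_n}$
converges almost surely to the uniform measure on the unit disc.

If $\omega(T)\le LT^{-\beta}$, then every centered $X$ with a doubly stochastic
profile satisfies
\begin{equation}\label{eq:poly-rate}
   \sup_{z\in\C}\Bigl|\frac1n\E\log|\det(X-z)|-\Phi(z)\Bigr|\le C\sigma_*^{\,c},
\end{equation}
where $\Phi(z)=\frac12(|z|^2-1)$ for $|z|\le1$ and $\Phi(z)=\log|z|$ for
$|z|\ge1$.
\end{corollary}

This includes periodic band matrices in every dimension with any diverging
bandwidth, and random weights on an arbitrary regular directed graph of
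diverging degree. Condition \eqref{H2} cannot be dropped: with random signs,
$X_n$ can be nilpotent with probability tending to one
(Example~\ref{ex:signs}). Our results therefore do not contain the theorems
for discrete entries in \cite{TV,CHNR,HanBand}.

The proof begins with an inequality that needs neither \eqref{H1} nor
\eqref{H2}, and no smallness.

\begin{theorem}[Second moment]
\label{thm:second}
For every $n$, $A$ and $S$,
\[
   \Delta(\Xf)^{2n}\ \le\ \E|\det X|^2\ \le\ e^{3n}\,\Delta(\Xf)^{2n}.
\]
\end{theorem}

For $A=0$ and doubly stochastic $S$, the first inequality is Friedland's bound
$\per S\ge e^{-n}$ \cite{Friedland}. It belongs to the family of capacity
inequalities for stable polynomials developed by Gurvits \cite{Gurvits} and by
Anari and Oveis Gharan \cite{AOG}.

\medskip
\textbf{Mechanism of the proof.}
We regularize $|\det X|^2$ by two positive diagonal matrices $x,y$. In these
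variables the free log-determinant solves a Hamilton--Jacobi equation. The
logarithm of the expected determinant solves the same equation with an extra
term, which is nonnegative because the expected determinant is a stable
polynomial. This gives the lower bound for the second moment. The extra term
is small, and the regularized determinant fluctuates little, when
$s_{ij}\ll x_iy_j$. The central step is to find such $x,y$ that hardly change
the free determinant. Scalar regularizations fail in general. We use a convex
minimization, a diagonal counterpart of the balanced scales of \cite{Kargin}.

After a truncation, the second and fourth moments of the determinant then
agree with the free prediction up to $e^{o(n)}$. So the prediction is reached
with probability $e^{-o(n)}$. On the other hand, $\log|\det X|$ has
exponential concentration by a martingale argument over the rows. Hence the
prediction is the typical value. This way of combining a weak second moment
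bound with concentration goes back to Frieze \cite{Frieze}.

\medskip
\textbf{Organization of the paper.}
Section~\ref{sec:scalar} contains model computations.
Section~\ref{sec:free} collects the properties of the regularized free
determinant, and Section~\ref{sec:second} compares it with the second moment.
Section~\ref{sec:scales} constructs the scales and proves
Theorem~\ref{thm:second}. Section~\ref{sec:concentration} proves
concentration, and Section~\ref{sec:comparison} proves Theorem~\ref{thm:main}.
Sections~\ref{sec:brown} and~\ref{sec:ds} prove Theorem~\ref{thm:brown} and
Corollary~\ref{cor:circular}, with an application to the permanent.
Section~\ref{sec:questions} states open questions, and
Appendix~\ref{app:small-ball} proves a small-ball estimate.

\section{The scalar model}
\label{sec:scalar}

Take $n=1$, $A=0$, and let $X=\xi$ be a standard complex Gaussian. The free
model is a circular variable, which has $\log\Delta=-\frac12$. With $\gamma$
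denoting Euler's constant, the three quantities that we compare are
\[
   2\log\Delta(\Xf)=-1,\qquad \E\log|X|^2=-\gamma,\qquad \log\E|X|^2=0 .
\]
They are distinct, and rescaling $X$ does not change their differences. For
the constant profile $s_{ij}=1/n$, in contrast, $\Delta(\Xf)^{2n}=e^{-n}$ and
$\E|\det X|^2=n!/n^n$. The gap per row closes when the randomness of a row is
shared among many entries.

\subsection*{The size of the error}
Let $X=\operatorname{diag}(\sigma\xi_1,\dots,\sigma\xi_k,1,\dots,1)$ with
independent complex Gaussians $\xi_i$ and small $\sigma$. Then
\[
   \log\Delta(\Xf)=\frac kn\Bigl(\log\sigma-\frac12\Bigr),\qquad
   \frac1n\E\log|\det X|-\log\Delta(\Xf)=\frac kn\cdot\frac{1-\gamma}2 .
\]
For $k=n$ the error does not tend to zero with $\sigma$, so \eqref{eq:main}
must involve $\log^-\Delta(\Xf)$. For $k\approx n/\log(1/\sigma)$ the
determinant $\Delta(\Xf)$ is bounded below, and the error has order
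$1/\log(1/\sigma_*)$.

\subsection*{Why a scalar regularization is not enough}
Let $S=0$ and $A=J-z$, where $J$ is the nilpotent upper shift and $0<|z|<1$.
Then $\frac1n\log|\det A|^2=\log|z|^2<0$, whereas
$\liminf_n\frac1n\log\det(\rho^2+A^*A)\ge0$ for every fixed $\rho>0$. One
exponentially small singular value accounts for the difference. Now regularize
row $i$ by $x_i=\rho r^i$ and column $j$ by $y_j=\rho r^{-j}$. As $r\to0$,
\[
   \frac1n\log\Bigl(\det(x)\det(y+A^*x^{-1}A)\Bigr)
   \longrightarrow\log(|z|^2+\rho^2),
\]
which is close to the correct value. Section~\ref{sec:scales} produces a
suitable diagonal regularization for every $A$ and $S$.

\section{The regularized free determinant}
\label{sec:free}

A \emph{scale} is a pair $x,y\in(0,\infty)^n$. We identify $x$ and $y$ with
diagonal matrices. For $M\in M_n(\C)$ put
\begin{equation}\label{eq:p}
\begin{split}
   p_M(x,y)&:=\det\begin{pmatrix}x&M\\-M^*&y\end{pmatrix}
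   =\det(x)\det(y+M^*x^{-1}M)\\
   &\phantom{:}=\sum_{|I|=|J|}x^Iy^J\,|\det M_{I^c,J^c}|^2 .
\end{split}
\end{equation}
The sum is over subsets of $\{1,\dots,n\}$, with $x^I=\prod_{i\in I}x_i$, and
the last equality is the Cauchy--Binet formula. The free analogue of
$\log p_X$ is
\begin{equation}\label{eq:f}
\begin{split}
   f(x,y)&:=\sum_i\log x_i+(\Tr\otimes\tau)\log\bigl(y+\Xf^*x^{-1}\Xf\bigr)\\
   &\phantom{:}=\sum_j\log y_j+(\Tr\otimes\tau)\log\bigl(x+\Xf y^{-1}\Xf^*\bigr).
\end{split}
\end{equation}
The function $f$ is smooth and increasing in each variable. It satisfies
$f(\lambda x,y/\lambda)=f(x,y)$ for $\lambda>0$, and
$f\ge\sum_i\log x_i+\sum_j\log y_j$. By monotone convergence,
\[
   f_0:=2n\log\Delta(\Xf)=\lim_{\rho\downarrow0}f(\rho\mathbf1,\rho\mathbf1)
   =\inf_{x,y}f(x,y)\ \in[-\infty,\infty).
\]

We use two known facts about a self-adjoint matrix semicircle $H$ with mean
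$a$ and covariance map $\eta$. Let $D\succ0$ be a matrix, and put
$G=(\mathrm{id}\otimes\tau)(iD-H)^{-1}$. First, by \cite{HRS}, $G$ is the unique
solution with $\Ima G\prec0$ of the Dyson equation
\begin{equation}\label{eq:dyson}
   G^{-1}+\eta(G)=iD-a .
\end{equation}
Second,
\begin{equation}\label{eq:closed}
   (\Tr\otimes\tau)\log|iD-H|=-\log|\det G|+\tfrac12\Rea\Tr\bigl(G\eta(G)\bigr).
\end{equation}
This is the closed determinant identity \cite[Theorem~3.1]{Kargin}, applied to
$D^{-1/2}HD^{-1/2}$ at the point $i$.

\begin{lemma}[Derivatives and convexity]
\label{lem:free}
Let $u=\nabla_xf$ and $v=\nabla_yf$.
\begin{enumerate}
\item[(i)] For all $i,j$, we have $u_i,v_j>0$ and
\[
   u_i\bigl(x_i+(Sv)_i\bigr)\le1,\qquad v_j\bigl(y_j+(S^{\mathsf T}u)_j\bigr)\le1 .
\]
\item[(ii)] As a function of $S$, $f$ is continuous, and
$\partial f/\partial s_{ij}=u_iv_j$ whenever $s_{ij}>0$.
\item[(iii)] The function $f$ is convex in the variables $(\log x_i,\log y_j)$.
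\end{enumerate}
\end{lemma}

\begin{proof}
Take
\[
   H=\begin{pmatrix}0&\Xf\\\Xf^*&0\end{pmatrix},\qquad D=x\oplus y .
\]
Then $f=(\Tr\otimes\tau)\log|iD-H|$, and
\[
   \eta(M)=\sum_{i,j}s_{ij}\bigl(M_{n+j,n+j}E_{ii}+M_{ii}E_{n+j,n+j}\bigr).
\]
The diagonal blocks of $(iD-H)^{-1}$ are $-i(x+\Xf y^{-1}\Xf^*)^{-1}$ and
$-i(y+\Xf^*x^{-1}\Xf)^{-1}$. Differentiating \eqref{eq:f} shows that $u,v$ are
positive and that the diagonal of $G$ is $-i(u,v)$. Thus \eqref{eq:dyson} reads
\[
   G^{-1}=i(x'\oplus y')-a,\qquad x'=x+Sv,\quad y'=y+S^{\mathsf T}u .
\]
Inverting this matrix gives
\[
   u_i=\bigl[(x'+Ay'^{-1}A^*)^{-1}\bigr]_{ii},\qquad
   v_j=\bigl[(y'+A^*x'^{-1}A)^{-1}\bigr]_{jj}.
\]
Hence $u_ix_i'\le1$ and $v_jy_j'\le1$, which is (i). The same formulas say that
$(u,v)=(\nabla\log p_A)(x',y')$.

Identity \eqref{eq:closed} becomes
\[
   f(x,y)=\log p_A(x+Sv,\,y+S^{\mathsf T}u)-u^{\mathsf T}Sv .
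\]
The right-hand side is stationary in $(u,v)$ by the preceding sentence. The
quantities $f,u,v$ are smooth functions of the $\sigma_{ij}$, by their
resolvent expressions. So we may differentiate in $s_{ij}>0$ with $u,v$ held
fixed. The result is $u_iv_j+u_iv_j-u_iv_j$, which proves (ii).

For (iii), replace $\Xf$ by $x^{-1/2}\Xf y^{-1/2}$. This changes $f$ by a
translation and a constant in the logarithmic variables, so it suffices to
compute the Hessian at $x=y=\mathbf1$. Let $h$ be a real diagonal $2n\times2n$
matrix, and put
\[
   B=\begin{pmatrix}0&\Xf\\-\Xf^*&0\end{pmatrix}=\int i\lambda\,dP(\lambda),
   \qquad\Gamma=(1+B)^{-1}.
\]
In the direction $h$, the function is
$t\mapsto\Rea(\Tr\otimes\tau)\log(e^{th}+B)$. Its second derivative at $0$ is
$\Rea(\Tr\otimes\tau)(\Gamma h(1-\Gamma)h)$. The measure
$dm(\lambda,\lambda')=(\Tr\otimes\tau)(dP(\lambda)\,h\,dP(\lambda')\,h)$ is
positive and symmetric. Therefore the second derivative equals
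\[
   \int\Rea\frac{i\lambda'}{(1+i\lambda)(1+i\lambda')}\,dm
   =\frac12\int\frac{(\lambda+\lambda')^2}{(1+\lambda^2)(1+\lambda'^2)}\,dm\ge0 .
   \qedhere
\]
\end{proof}

\section{The second moment and the Dyson equation}
\label{sec:second}

Put $Z(x,y):=\E\,p_X(x,y)$, so that $Z(0,0)=\E|\det X|^2$. Each minor in
\eqref{eq:p} is an affine function of $\xi_{ij}$, and the coefficient of
$\xi_{ij}$ is $\pm\sigma_{ij}$ times the minor with row $i$ and column $j$ also
deleted. Averaging one entry at a time gives
\begin{equation}\label{eq:Z}
   Z=\prod_{i,j}\bigl(1+s_{ij}\partial_{x_i}\partial_{y_j}\bigr)p_A
   =\exp\Bigl(\sum_{i,j}s_{ij}\partial_{x_i}\partial_{y_j}\Bigr)p_A .
\end{equation}
The second form holds because $p_A$ is affine in each variable. In particular,
$Z$ depends only on $A$ and $S$. It is affine in each variable, has
nonnegative coefficients, and satisfies $Z(\lambda x,y/\lambda)=Z(x,y)$.

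\subsection{Correlation inequalities}
The next lemma combines the Heilmann--Lieb and Lieb--Sokal argument
\cite{HL,LS} with the Rayleigh inequality for stable polynomials
\cite{Branden}. We include the short proof.

\begin{lemma}[Signs of the second derivatives]
\label{lem:rayleigh}
Let $U=\log Z$. At every scale, and for all $i,j,k$,
\[
   \partial_{x_i}\partial_{y_j}U\ge0,\qquad\partial_{x_i}\partial_{x_k}U\le0 .
\]
\end{lemma}

\begin{proof}
Call a polynomial \emph{stable} if it has no zero with all $\Ima x_i>0$ and
all $\Ima y_j<0$. The polynomial $p_A$ is stable, because up to sign it is the
determinant of
$\left(\begin{smallmatrix}x&A\\A^*&-y\end{smallmatrix}\right)$, whose imaginary
part is then positive definite.

Let $P$ be stable and affine in each variable, and let $s\ge0$. We claim that
$(1+s\partial_{x_i}\partial_{y_j})P$ is stable. Fix the other variables in their
half-planes and write
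\begin{equation}\label{eq:biaffine}
   P(x_i,y_j)=a_0+a_1x_i+a_2y_j+a_3x_iy_j .
\end{equation}
There is nothing to prove if $a_3=0$. Otherwise $a_2+a_3x_i$ is the limit of
$P/y_j$ as $y_j\to-i\infty$. By Hurwitz's theorem it has no zero with
$\Ima x_i>0$. So $w=a_3/(a_2+a_3x_i)$ has negative imaginary part, and
$P(x_i,y_j)+sa_3=P(x_i,y_j+sw)\ne0$. This proves the claim, and $Z$ is stable by
\eqref{eq:Z}.

Now fix all variables except $x_i,y_j$ at positive values. By Hurwitz's theorem
again, the resulting nonzero real polynomial \eqref{eq:biaffine} is stable.
Suppose that $a_0a_3-a_1a_2<0$. For $\Ima x_i>0$ it vanishes at
\[
   y_j=-\frac{a_0+a_1x_i}{a_2+a_3x_i},\qquad\text{where}\quad
   \Ima y_j=\frac{(a_0a_3-a_1a_2)\Ima x_i}{|a_2+a_3x_i|^2}<0,
\]
a contradiction. Hence $Z^2\,\partial_{x_i}\partial_{y_j}U=a_0a_3-a_1a_2\ge0$. For
$x_i$ and $x_k$ with $k\ne i$, both variables range over the upper half-plane,
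and the same argument gives the opposite sign. Finally,
$\partial_{x_i}^2U=-(\partial_{x_i}U)^2$.
\end{proof}

\subsection{Comparison along characteristics}
For a scale $(x,y)$, define the \emph{normalized profile} and its sum of row
maxima by
\[
   \widehat s_{ij}:=\frac{s_{ij}}{x_iy_j},\qquad
   \EE(x,y):=\sum_i\max_j\widehat s_{ij}.
\]

\begin{proposition}[Regularized second moment]
\label{prop:annealed}
At every scale,
\begin{equation}\label{eq:annealed}
   \boxed{\;f(x,y)\le\log Z(x,y)\le f(x,y)+\EE(x,y).\;}
\end{equation}
In particular, $f_0\le\log\E|\det X|^2\le f(x,y)+\EE(x,y)$.
\end{proposition}

\begin{proof}
For $0\le t\le1$, let $f^t$ and $U^t$ be the functions $f$ and $\log Z$ for the
profile $tS$. Both equal $\log p_A$ at $t=0$. For $t>0$,
Lemma~\ref{lem:free}(ii) and \eqref{eq:Z} give
\[
   \partial_tf^t=(\nabla_xf^t)^{\mathsf T}S\,\nabla_yf^t,\qquad
   \partial_tU^t=(\nabla_xU^t)^{\mathsf T}S\,\nabla_yU^t+R^t,
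\]
where $R^t=\sum_{i,j}s_{ij}\partial_{x_i}\partial_{y_j}U^t$.

We first show that $0\le R^t\le\EE$. The lower bound follows from
Lemma~\ref{lem:rayleigh}. The invariance under $(\lambda x,y/\lambda)$ gives
$\sum_jy_j\partial_{y_j}U^t=\sum_kx_k\partial_{x_k}U^t$. Differentiate this in
$x_i$ and apply Lemma~\ref{lem:rayleigh}:
\[
   \sum_jy_j\,\partial_{x_i}\partial_{y_j}U^t
   =\partial_{x_i}U^t+\sum_kx_k\,\partial_{x_i}\partial_{x_k}U^t
   \le\partial_{x_i}U^t\le\frac1{x_i}.
\]
The terms on the left are nonnegative. Hence
$\sum_js_{ij}\partial_{x_i}\partial_{y_j}U^t\le\max_j\widehat s_{ij}$, and we sum
over $i$.

The difference $W=U^t-f^t$ satisfies the linear equation
\[
   \partial_tW=(\nabla_xW)^{\mathsf T}S\,\nabla_yU^t
      +(\nabla_xf^t)^{\mathsf T}S\,\nabla_yW+R^t .
\]
Solve
\[
   \dot x(t)=-S\,\nabla_yU^t,\qquad\dot y(t)=-S^{\mathsf T}\nabla_xf^t
\]
backward in time from $(x(1),y(1))=(x,y)$. We have
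$0\le\partial_{y_j}U^t\le1/y_j$ and $0\le\partial_{x_i}f^t\le1/x_i$. So all
coordinates increase, at bounded speed, as $t$ decreases. The solution
therefore exists down to $t=0$. Along it,
\[
   \frac d{dt}W\bigl(t,x(t),y(t)\bigr)=R^t\bigl(x(t),y(t)\bigr)\in[0,\EE(x,y)],
\]
because $\EE$ is decreasing in every variable. Since $W=0$ at $t=0$,
integration gives \eqref{eq:annealed}. For the last statement, let $x,y\to0$ in
the lower bound, and use $Z(0,0)\le Z(x,y)$ in the upper bound.
\end{proof}

\section{Balanced scales}
\label{sec:scales}

We need a scale at which $f-f_0$ and $\EE$ are both small compared with $n$.
We first find a scale where $f-f_0$ is small and the normalized profile is
bounded, by a constant independent of $n$, $A$ and $S$. Convexity then makes
the normalized profile small.

\begin{lemma}[A scale with bounded normalized profile]
\label{lem:balanced}
Let $0<\delta\le1$, and let $F>f_0$ be a real number. There is a scale such that
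\[
   f(x,y)+\delta^3\sum_{i,j}\widehat s_{ij}\le F+3\delta n
   \qquad\text{and}\qquad
   \sum_j\widehat s_{ij}\le\delta^{-3}\quad\text{for all }i .
\]
\end{lemma}

\begin{proof}
Add $\rho>0$ to every entry of $S$. By Lemma~\ref{lem:free}(ii), the new
function $f$ decreases pointwise to the old one as $\rho\downarrow0$. So its
infimum is less than $F$ for small $\rho$. A scale that works for the enlarged
profile also works for $S$. We may therefore assume that all $s_{ij}>0$.

For $\mu>0$ put
\[
   V(\mu):=\inf_{x,y}\Bigl\{f(x,y)+\mu\sum_{i,j}\frac{s_{ij}}{x_iy_j}\Bigr\}.
\]
The expression in braces is invariant under $(\lambda x,y/\lambda)$, and it is
at least
\[
   \sum_{i,j}\Bigl(\frac1n\log(x_iy_j)+\frac{\mu s_{ij}}{x_iy_j}\Bigr).
\]
Each summand is bounded below and tends to $+\infty$ when $x_iy_j$ tends to $0$
or $\infty$. Hence the infimum is attained.

At a minimizer, put $m_{ij}=\mu\widehat s_{ij}$, $r_i=x_iu_i$ and $k_j=y_jv_j$.
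Stationarity says that
\[
   \sum_jm_{ij}=r_i,\qquad\sum_im_{ij}=k_j .
\]
By Lemma~\ref{lem:free}(i), we have $r_i\le1$ and
\[
   \sum_{i,j}m_{ij}r_ik_j=\mu\sum_{i,j}s_{ij}u_iv_j\le\mu n .
\]
H\"older's inequality with three factors gives
\begin{equation}\label{eq:holder}
   \sum_{i,j}m_{ij}
   \le\Bigl(\sum_{i,j}m_{ij}r_ik_j\Bigr)^{1/3}
      \Bigl(\sum_{i,j}\frac{m_{ij}}{r_i}\Bigr)^{1/3}
      \Bigl(\sum_{i,j}\frac{m_{ij}}{k_j}\Bigr)^{1/3}
   \le\mu^{1/3}n .
\end{equation}

The function $V$ is an infimum of affine functions, so it is concave, and
$\sum_{i,j}\widehat s_{ij}$ at a minimizer is a supergradient. By
\eqref{eq:holder}, $V'(\mu)\le\mu^{-2/3}n$ almost everywhere. Also
$V(\mu)\to\inf f=f_0$ as $\mu\downarrow0$. Integration yields
$V(\mu)\le f_0+3\mu^{1/3}n$. A minimizer for $\mu=\delta^3$ has both required
properties, since $\sum_j\widehat s_{ij}=r_i/\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
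The lower bound is part of Proposition~\ref{prop:annealed}. For the upper bound,
apply Lemma~\ref{lem:balanced} with $\delta=1$. Since
$\EE\le\sum_{i,j}\widehat s_{ij}$, Proposition~\ref{prop:annealed} gives
$\log\E|\det X|^2\le F+3n$ for every $F>f_0$.
\end{proof}

\begin{proposition}[A scale with small normalized profile]
\label{prop:scale}
Suppose that $\frac1n\E\|X\|_{\mathrm{HS}}^2\le K$ with $K\ge1$, and that
$\Delta(\Xf)>0$. Put $\Lambda=\log(1+K)+2\log^-\Delta(\Xf)$. For every
$0<\delta<1$ there is a scale with
\[
   f(x,y)-f_0\le\delta(4+\Lambda)\,n,\qquad
   \EE(x,y)\le\delta^{-3}\sigma_*^{2\delta}\,n,\qquad
   \sum_{i,j}\widehat s_{ij}\le K\delta^{-3}n .
\]
\end{proposition}

\begin{proof}
Let $(x^\circ,y^\circ)$ be given by Lemma~\ref{lem:balanced} with
$F=f_0+\delta n$, and let $s^\circ_{ij}$ be its normalized profile. Move a
fraction $\delta$ of the way toward $(\mathbf1,\mathbf1)$ in logarithmic
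coordinates:
\[
   x_i=(x_i^\circ)^{1-\delta},\qquad y_j=(y_j^\circ)^{1-\delta}.
\]
Jensen's inequality gives $f(\mathbf1,\mathbf1)\le n\log(1+K)\le f_0+\Lambda n$.
By Lemma~\ref{lem:free}(iii),
\[
   f(x,y)\le(1-\delta)(f_0+4\delta n)+\delta(f_0+\Lambda n),
\]
which implies the first bound. The new normalized profile is
\[
   \widehat s_{ij}=(s^\circ_{ij})^{1-\delta}s_{ij}^{\,\delta}
   \le\delta^{-3}s_{ij}^{\,\delta}.
\]
The second bound follows from the concavity of $t\mapsto t^\delta$. The third
follows from H\"older's inequality, since
$\sum s_{ij}^\circ\le\delta^{-3}n$ and $\sum s_{ij}\le Kn$.
\end{proof}

\section{Concentration of the logarithmic determinant}
\label{sec:concentration}

This is the only part of the argument that uses \eqref{H2}. The determinant is
an affine function of each row, and such functions obey a uniform small-ball
bound.

\begin{lemma}[One row]
\label{lem:row}
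Let $\ell=w+\sum_ja_j\xi_j$, where $w,a_j\in\C$ and the $\xi_j$ are independent,
centered, of variance one, and satisfy \eqref{H2}. If $\E|\ell|^2=1$, then
$\PP(|\ell|\le t)\le Ct^c$ for all $t>0$.
\end{lemma}

The proof is in Appendix~\ref{app:small-ball}. Since also
$\PP(|\ell|>t)\le t^{-2}$, the variable $\log|\ell|$ has exponential tails with
uniform constants. Hence there is $\theta_0=\theta_0(L,\beta)\in(0,1)$ such that
\begin{equation}\label{eq:row}
   \E\log|\ell|^2\ge-C,\qquad
   \E\,e^{\theta(\log|\ell|-\E\log|\ell|)}\le e^{C\theta^2}
   \quad(|\theta|\le\theta_0).
\end{equation}

The first assertion of the next proposition follows Barvinok's argument for
Gaussian entries \cite{Barvinok}.

\begin{proposition}[A crude bound and concentration]
\label{prop:concentration}
Assume \eqref{H2} and $\Delta(\Xf)>0$. Then $Y:=\log|\det X|$ is integrable,
\begin{equation}\label{eq:crude}
   |2\E Y-f_0|\le Cn,
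\end{equation}
and
\begin{equation}\label{eq:mgf}
   \E\,e^{\theta(Y-\E Y)}\le e^{C\theta^2n}\qquad(|\theta|\le\theta_0).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal F_k$ be generated by the first $k$ rows, and let $\E_k$ denote
integration over row $k$ alone. Put $Z_k=\E[|\det X|^2\mid\mathcal F_k]$. By
Theorem~\ref{thm:second}, $Z_0>0$.

Fix the first $k-1$ rows and suppose that $Z_{k-1}>0$. Weight the law of rows
$k+1,\dots,n$ by $\E_k|\det X|^2/Z_{k-1}$. This gives a probability measure that
does not depend on row $k$. With respect to it, $Z_k/Z_{k-1}$ is the average of
$|\ell|^2$, where
\[
   \ell=\frac{\det X}{(\E_k|\det X|^2)^{1/2}}
\]
is a function of row $k$ of the form in Lemma~\ref{lem:row}. By Jensen's
inequality and \eqref{eq:row},
$\E[\log(Z_k/Z_{k-1})\mid\mathcal F_{k-1}]\ge-C$. In particular $Z_k>0$ almost
surely. Summing over $k$ shows that $Y$ is integrable and that
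\[
   \log Z_0-Cn\le2\E Y\le\log Z_0 .
\]
Theorem~\ref{thm:second} now gives \eqref{eq:crude}.

By independence of the rows, the Doob martingale of $Y$ has increments
$d_k=\E[Y-\E_kY\mid\mathcal F_k]$. With all other rows fixed,
$Y-\E_kY=\log|\ell|-\E_k\log|\ell|$. Jensen's inequality and \eqref{eq:row} give
\[
   \E[e^{\theta d_k}\mid\mathcal F_{k-1}]
   \le\E\bigl[\E_ke^{\theta(Y-\E_kY)}\bigm|\mathcal F_{k-1}\bigr]\le e^{C\theta^2}.
\]
Iterating over $k$ proves \eqref{eq:mgf}.
\end{proof}

\section{The determinant comparison}
\label{sec:comparison}

We now show that a good scale forces the typical determinant to agree with the
free one.

\begin{proposition}[Comparison at a given scale]
\label{prop:comparison}
Assume \eqref{H1}, \eqref{H2} and $\Delta(\Xf)>0$. Let $(x,y)$ be any scale. Let
$T\ge1$ satisfy $\omega(T)\le\frac14$, and let $0<\zeta\le1$. Put
\begin{equation}\label{eq:kappa}
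   \kappa:=\frac{f(x,y)-f_0}n+\frac{T^2\EE(x,y)}n+\zeta
   +\omega(T)\Bigl(1+\frac1{\zeta n}\sum_{i,j}\widehat s_{ij}\Bigr).
\end{equation}
Then
\[
   \Bigl|\frac1n\E\log|\det X|-\log\Delta(\Xf)\Bigr|\le C\sqrt\kappa .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:crude} we may assume that $2\sqrt\kappa\le\theta_0$. Replacing $X$ by
$x^{-1/2}Xy^{-1/2}$ subtracts the same constant from $2Y$, $f_0$ and $f(x,y)$,
and turns the profile into $(\widehat s_{ij})$. So we may also assume that
$x=y=\mathbf1$ and $\widehat s_{ij}=s_{ij}$. By Proposition~\ref{prop:annealed},
\begin{equation}\label{eq:upper}
   2\E Y\le\log Z(0,0)\le\log Z(\mathbf1,\mathbf1)\le f_0+\kappa n .
\end{equation}
It remains to bound $\E Y$ from below.

Write $\omega=\omega(T)$ and $m_i=\max_js_{ij}$. Put
$T_{ij}^2=\max(T^2,\zeta/s_{ij})$, with $T_{ij}=\infty$ if $s_{ij}=0$, and define
\[
   \Omega=\{|\xi_{ij}|\le T_{ij}\text{ for all }i,j\},\qquad
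   \psi(q)=\log\E\bigl[|\det X|^{2q};\Omega\bigr].
\]
By \eqref{H1}, $\PP(|\xi_{ij}|>T_{ij})\le\omega/T_{ij}^2\le\frac14$. Moreover,
\begin{equation}\label{eq:cost}
   \sum_{i,j}\frac\omega{T_{ij}^2}\le\frac\omega\zeta\sum_{i,j}s_{ij}\le\kappa n .
\end{equation}
Hence $\PP(\Omega)\ge e^{-2\kappa n}$.

\smallskip\noindent
\emph{Step 1: a lower bound for $\psi(1)$.}
Since $\xi_{ij}$ is centered, \eqref{H1} gives
$|\E[\xi_{ij};|\xi_{ij}|\le T_{ij}]|\le\omega/T_{ij}$. So for $a,b\in\C$,
\begin{align*}
   \E\bigl[|a+b\xi_{ij}|^2;|\xi_{ij}|\le T_{ij}\bigr]
   &\ge\Bigl(1-\frac\omega{T_{ij}^2}\Bigr)|a|^2-\frac{2\omega}{T_{ij}}|ab|
      +(1-\omega)|b|^2\\
   &\ge\Bigl(1-\frac{2\omega}{T_{ij}^2}\Bigr)\,
      \E\bigl|a+\sqrt{1-2\omega}\,b\,\xi_{ij}\bigr|^2 .
\end{align*}
Apply this to the determinant, one entry at a time. By \eqref{eq:cost},
$e^{\psi(1)}$ is at least $e^{-4\kappa n}$ times the second moment of the
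determinant for the profile $(1-2\omega)S$. By \eqref{eq:Z}, the second moment
for the profile $tS$ is a polynomial in $t$ of degree at most $n$, with
nonnegative coefficients. Therefore
\begin{equation}\label{eq:psi1}
   \psi(1)\ge-4\kappa n+n\log(1-2\omega)+\log Z(0,0)\ge f_0-8\kappa n ,
\end{equation}
where the last step uses Proposition~\ref{prop:annealed} and $\omega\le\kappa$.

\smallskip\noindent
\emph{Step 2: an upper bound for $\psi(2)$.}
Let $\E'$ and $\Var'$ refer to the law conditioned on $\Omega$, under which the
entries are still independent. Let $X_1,\dots,X_n$ be the rows of $X$, and put
\[
   \mathcal D=\det(I+X^*X)\ge|\det X|^2,\qquad
   \mathcal D_k=\E'[\mathcal D\mid\mathcal F_k].
\]
With $N_k=I+\sum_{i\ne k}X_i^*X_i\succeq I$ we have
$\mathcal D=\det(N_k)(1+X_kN_k^{-1}X_k^*)$. Average over the rows after the
$k$th. Given $\mathcal F_{k-1}$, the variable $\mathcal D_k$ is then a positive
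constant times
\[
   Q=1+X_kMX_k^*,
\]
where $M$ is $\mathcal F_{k-1}$-measurable and $0\preceq M\preceq I$.

Fix such an $M$ and write $X_k=b+w$ with $b=\E'X_k$. The coordinates $w_j$ are
independent and centered, and
\[
   s_j':=\E'|w_j|^2\le2m_k,\qquad|w_j|^2\le4s_{kj}T_{k j}^2\le4(T^2m_k+\zeta)
\]
(with $w_j=0$ if $s_{kj}=0$). We have $\E'Q=1+bMb^*+\sum_jM_{jj}s_j'$. Using
$M^2\preceq M$, we obtain
\begin{align*}
   \Var'\bigl(2\Rea\,wMb^*\bigr)
   &\le4\sum_js_j'\,|(Mb^*)_j|^2\le8m_k\,bMb^*,\\
   \Var'\bigl(wMw^*\bigr)
   &\le\sum_jM_{jj}^2\,\E'|w_j|^4+2\sum_{j\ne l}|M_{jl}|^2s_j's_l'
   \le8(T^2m_k+\zeta)\sum_jM_{jj}s_j' .
\end{align*}
Hence $\Var'Q\le16(T^2m_k+\zeta)(\E'Q)^2$, that is,
\[
   \E'[\mathcal D_k^2\mid\mathcal F_{k-1}]
   \le\bigl(1+16(T^2m_k+\zeta)\bigr)\mathcal D_{k-1}^2 .
\]
Since $\sum_km_k=\EE$, iteration gives
$\E'\mathcal D^2\le e^{16\kappa n}(\E'\mathcal D)^2$. Finally,
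$\E'\mathcal D\le Z(\mathbf1,\mathbf1)/\PP(\Omega)$. With \eqref{eq:upper} this
yields
\begin{equation}\label{eq:psi2}
   \psi(2)\le16\kappa n+2\log Z(\mathbf1,\mathbf1)-\log\PP(\Omega)
   \le2f_0+20\kappa n .
\end{equation}

\smallskip\noindent
\emph{Step 3: extrapolation to small moments.}
The function $\psi$ is convex by H\"older's inequality. For $0<q<1$,
\eqref{eq:psi1} and \eqref{eq:psi2} therefore imply
\[
   \psi(q)\ge(2-q)\psi(1)-(1-q)\psi(2)\ge qf_0-36\kappa n .
\]
On the other hand, \eqref{eq:mgf} gives $\psi(q)\le2q\,\E Y+Cq^2n$ when
$2q\le\theta_0$. Taking $q=\sqrt\kappa$, we find
$2\E Y\ge f_0-C\sqrt\kappa\,n$. Together with \eqref{eq:upper}, this proves the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The tail bound \eqref{eq:tail} follows from \eqref{eq:mgf} and Markov's
inequality.

Let $0<\delta\le\frac14$, and choose $T\ge1$ with $\omega(T)\le\delta^5/K$.
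Suppose that
\begin{equation}\label{eq:condition}
   T^2\sigma_*^{2\delta}\le\delta^4 .
\end{equation}
Apply Proposition~\ref{prop:comparison} with $\zeta=\delta$ and the scale of
Proposition~\ref{prop:scale}. The four terms of \eqref{eq:kappa} are at most
$\delta(4+\Lambda)$, $\delta$, $\delta$ and $2\delta$. Hence
\[
   \Bigl|\frac1n\E\log|\det X|-\log\Delta(\Xf)\Bigr|
   \le C\sqrt{\delta\bigl(8+\log(1+K)+2\log^-\Delta(\Xf)\bigr)} .
\]
Given $\eps$, choose $\delta$ small, then $T$, and then $\sigma_0$ so that
\eqref{eq:condition} holds for $\sigma_*\le\sigma_0$. This proves
\eqref{eq:main}.

If $\omega(T)\le LT^{-\beta}$, take $T=(KL\delta^{-5})^{1/\beta}$. Then
\eqref{eq:condition} holds for
$\delta=C_K'\log\log(1/\sigma_*)/\log(1/\sigma_*)$, provided that $C_K'$ is large
and $\delta\le\frac14$. If this $\delta$ exceeds $\frac14$, the stated bound
follows from \eqref{eq:crude}.
\end{proof}

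\section{Brown measure}
\label{sec:brown}

\begin{proof}[Proof of Theorem~\ref{thm:brown}]
Let $K\ge1$ bound $\frac1n\E\|X_n\|_{\mathrm{HS}}^2$. Put
\[
   Y_n(z)=\log|\det(X_n-z)|,\qquad\Phi_n(z)=\int\log|w-z|\,d\nu_n(w).
\]
Thus $\Phi_n(z)$ is $\log\Delta$ of the free model of $X_n-z$. It is finite for
almost every $z$. Its negative part $\Phi_n^-$ satisfies
\begin{equation}\label{eq:negative}
   \int_\C\Phi_n^-(z)\,d^2z\le\int_\C\log^-|z|\,d^2z=\frac\pi2 .
\end{equation}
Let $\varphi\in C_c^2(\C)$ be real and supported in $\{|z|\le R\}$, and put
$g=\frac1{2\pi}\nabla^2\varphi$. By Green's formula,
\[
   \int\varphi\,d(\mu_{X_n}-\nu_n)
   =\int g\Bigl(\frac1n\E Y_n-\Phi_n\Bigr)d^2z
   +\frac1n\int g\,(Y_n-\E Y_n)\,d^2z .
\]

For $|z|\le R$, Theorem~\ref{thm:main} applies to $X_n-z$ with $2K+2R^2$ in place
of $K$. So there are $\eps_n\to0$, independent of $z$, such that
\[
   \Bigl|\frac1n\E Y_n(z)-\Phi_n(z)\Bigr|\le\eps_n\bigl(1+\Phi_n^-(z)\bigr)
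\]
for all large $n$ and almost every such $z$. By \eqref{eq:negative}, the first
integral tends to zero.

For the second integral, normalize $\int|g|\,d^2z=1$. Jensen's inequality for
the probability measure $|g|\,d^2z$, followed by \eqref{eq:mgf}, gives
\[
   \E\exp\Bigl(\theta\int g\,(Y_n-\E Y_n)\,d^2z\Bigr)\le e^{C\theta^2n}
   \qquad(|\theta|\le\theta_0).
\]
By the Borel--Cantelli lemma, the second term tends to zero almost surely.

Using a countable family of test functions, we conclude that almost surely
$\int\varphi\,d(\mu_{X_n}-\nu_n)\to0$ for all $\varphi\in C_c(\C)$. The Weyl
inequality for Brown measures \cite{Brown} gives $\int|w|^2\,d\nu_n\le K$. So the
$\nu_n$ are tight, and the conclusion extends to all bounded continuous
$\varphi$.
\end{proof}

\section{The doubly stochastic case and the permanent}
\label{sec:ds}

\begin{proof}[Proof of Corollary~\ref{cor:circular}]
We apply the previous sections with $A=-zI$ and $x=y=\rho\mathbf1$. Let $G_1$ be
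the $2\times2$ solution of \eqref{eq:dyson} for $n=1$ and $s_{11}=1$. Since the
row and column sums of $S$ equal $1$, the matrix $G_1\otimes I_n$ solves
\eqref{eq:dyson} for the profile $S$. By uniqueness it is the solution $G$. By
\eqref{eq:closed}, $\frac1nf(\rho\mathbf1,\rho\mathbf1)$ then has the same value
as in the case $n=1$. Letting $\rho\downarrow0$ shows that the free model has
the Brown measure of one circular variable. This is the uniform measure on
the unit disc, whose logarithmic potential is $\Phi$. The first assertion now
follows from Theorem~\ref{thm:brown}.

For the second, note that all coordinates of $u$ and $v$ are equal to one
number. Indeed, $G=G_1\otimes I_n$, and $\sum u_i=\sum v_j$ when
$x=y=\rho\mathbf1$. By Lemma~\ref{lem:free}(i), this number is at most $1$.
Integrating in $\rho$, we get, uniformly in $z$,
\begin{equation}\label{eq:ds-scale}
   f(\rho\mathbf1,\rho\mathbf1)-f_0\le2\rho n,\qquad
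   \EE=\rho^{-2}\sigma_*^2\,n,\qquad\sum_{i,j}\widehat s_{ij}=\rho^{-2}n .
\end{equation}
Take $\rho=\sigma_*^{2\beta/(3\beta+8)}\le1$, $\zeta=\rho$ and
$T=(4L\rho^{-4})^{1/\beta}$ in Proposition~\ref{prop:comparison}. Then
$\kappa\le C\rho$, which proves \eqref{eq:poly-rate}.
\end{proof}

For a nonnegative matrix $M=(m_{ij})$, formula \eqref{eq:Z} shows that
$|\det(\sqrt{m_{ij}}\,\xi_{ij})|^2$ is an unbiased estimator of $\per M$. For
Gaussian entries, Barvinok \cite{Barvinok} proved that it is accurate within a
factor $e^{O(n)}$. Subexponential accuracy was obtained under lower bounds on
the entries \cite{CV} and under expansion hypotheses \cite{RZ}. It suffices
that the doubly stochastic scaling of $M$ have small entries.

\begin{corollary}[The permanent estimator]
\label{cor:permanent}
Assume \eqref{H2}, and \eqref{H1} with $\omega(T)\le LT^{-\beta}$. Let
$M=D_1SD_2$, where $D_1,D_2$ are positive diagonal matrices and $S$ is doubly
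stochastic with parameter $\sigma_*$. For every $t>0$, with probability at
least $1-2e^{-cn\min(t,t^2)}$,
\[
   \Bigl|\log\bigl|\det(\sqrt{m_{ij}}\,\xi_{ij})\bigr|^2-\log\per M\Bigr|
   \le(C\sigma_*^{\,c}+2t)\,n .
\]
\end{corollary}

\begin{proof}
Diagonal scaling changes both logarithms by the same amount, so let $M=S$.
Here $f_0=-n$. Proposition~\ref{prop:annealed} and \eqref{eq:ds-scale}, with
$\rho=\sigma_*^{2/3}$, give $0\le\log\per S+n\le3\sigma_*^{2/3}n$. Combine this with
\eqref{eq:poly-rate} at $z=0$ and with \eqref{eq:mgf}.
\end{proof}

\begin{example}[Random signs]
\label{ex:signs}
Let $W$ be even and $n=NW$. Let $X$ consist of $W\times W$ blocks
$B_1,\dots,B_N$ in the cyclic positions $(k,k+1)$, with independent uniform
entries $\pm W^{-1/2}$, and zeros elsewhere. The profile is doubly stochastic,
and $\sigma_*^2=1/W$.

With probability $4^{-W^2}$, all entries of $B_k$ are positive, while $B_{k+1}$
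is positive in its upper half and negative in its lower half. In that case
$B_kB_{k+1}=0$. Let $W\to\infty$ with $N4^{-W^2}\to\infty$. With probability
tending to one, the event occurs for some odd $k<N$. Then $X^{N+1}=0$ and
$\mu_X=\delta_0$. So Corollary~\ref{cor:circular} fails without \eqref{H2}.
\end{example}

\section{Further questions}
\label{sec:questions}

\subsection*{Discrete entries}
In Example~\ref{ex:signs} the degree $W$ is below $\sqrt{\log n}$. The
obstruction is a rare local event, and it disappears when $W$ grows faster.
Our proof does not extend to that range, because Lemma~\ref{lem:row} fails for
laws with atoms.

\begin{question}
Does Corollary~\ref{cor:circular} hold for random signs and all doubly
stochastic profiles with $\max s_{ij}\le(\log n)^{-C}$, for some constant $C$?
\end{question}

\subsection*{Correlated entries}
Theorem~\ref{thm:main} does not extend to all Gaussian matrices. A complex
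Gaussian skew-symmetric matrix of odd size $n\ge3$ is singular, although its
free model has the Fuglede--Kadison determinant of a nonzero multiple of a
circular variable. The self-adjoint case, which is the setting of the main
formula of \cite{Kargin}, is not covered by our argument either.

\begin{question}
Does \eqref{eq:main} hold for Hermitian matrices with independent Gaussian
entries on and above the diagonal, with arbitrary mean and profile, when
$s_{ii}\ge\max_js_{ij}$ for all $i$?
\end{question}

\subsection*{An exact inequality}
In the Gaussian examples of Section~\ref{sec:scalar}, the free determinant lies
below the geometric mean of the random one. By Jensen's inequality, a general
statement of this kind would strengthen the lower bound in
Theorem~\ref{thm:second}.

\begin{question}
For independent standard complex Gaussian $\xi_{ij}$, is it true that
$\E\log|\det X|\ge n\log\Delta(\Xf)$ for every $A$ and $S$?
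\end{question}

\appendix

\section{The small-ball estimate}
\label{app:small-ball}

We use Esseen's form of the Kolmogorov--Rogozin inequality \cite{Esseen}. Let
$Y_j$ be independent real random variables, and let $\widetilde Y_j$ be the
difference of two independent copies of $Y_j$. Then, with an absolute constant
$C_0$,
\begin{equation}\label{eq:esseen}
   \sup_{w\in\mathbb R}\PP\Bigl(\Bigl|\sum_jY_j-w\Bigr|\le\lambda\Bigr)
   \le C_0\lambda\Bigl(\sum_j\E\min(\widetilde Y_j^2,\lambda^2)\Bigr)^{-1/2}
   \qquad(\lambda>0).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:row}]
We may assume $t\le\frac1{16}$. Put $\sigma^2=\sum_j|a_j|^2=1-|w|^2$ and
$a_*=\max_j|a_j|$. We distinguish three cases.

Suppose that $\sigma^2\le t$. Then $|w|-t\ge\frac12$, and Chebyshev's inequality
gives $\PP(|\ell|\le t)\le4t$.

Suppose that $a_*\ge t^{3/4}$. Condition on all variables except one whose
coefficient has modulus $a_*$. Then \eqref{H2} gives
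$\PP(|\ell|\le t)\le Lt^{\beta/4}$.

Suppose finally that $\sigma^2>t$ and $a_*<\lambda:=t^{3/4}$. Put
$t_0=(2L)^{-1/\beta}\le1$, and let $\widetilde\xi_j$ be the difference of two
independent copies of $\xi_j$. By \eqref{H2},
$\PP(|\widetilde\xi_j|>t_0)\ge\frac12$. Therefore
\[
   \sum_j\E\min\bigl(|a_j\widetilde\xi_j|^2,\lambda^2\bigr)\ge\tfrac12t_0^2\sigma^2 .
\]
At least half of this lower bound holds for one of the two families
$Y_j=\Rea(a_j\xi_j)$ and $Y_j=\Ima(a_j\xi_j)$. Apply \eqref{eq:esseen} to that
family. Since $t\le\lambda$, we get
\[
   \PP(|\ell|\le t)\le\frac{2C_0\lambda}{t_0\sigma}\le Ct^{1/4}.\qedhere
\]
\end{proof}

\end{document}
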